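\documentclass[runningheads]{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\edge}[2]{(#1,#2)}

\begin{document}

\title{Embedding $k$-Planar Graphs in $o(k)$ Pages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A graph is $k$-planar if it can be drawn with at most $k$ crossings per edge.
We show that every $k$-planar graph has a book embedding in
$O(k^{2/3}\log^8 k)$ pages, whatever its number of vertices.
In addition, $O(k^{1/2}\Delta^{1/4}\log^8 k)$ pages suffice if the maximum degree
is $\Delta$. Since $\Omega(k^{1/2})$ pages are sometimes necessary already for
logarithmic degree, the second bound is optimal up to a polylogarithmic factor
for graphs of polylogarithmic degree.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{book embedding} places the vertices of a graph in a linear ordering and
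distributes the edges over \emph{pages}. Edges
$\edge{a_1}{b_1},\ldots,\edge{a_s}{b_s}$ form a \emph{twist} of size $s$ if
\[
a_1<\cdots<a_s<b_1<\cdots<b_s ,
\]
and no page may contain a twist of size two. The least possible number of pages is
the \emph{book thickness} or stack number of the graph.

Four pages suffice for planar graphs \cite{y89} and are sometimes
needed \cite{bkkpru,y20}. The complete graph $K_n$ with $n\ge4$ has book thickness
$\lceil n/2\rceil$ \cite{bk}. Malitz has proved the bounds $O(\sqrt m)$ for graphs
with $m$ edges \cite{m-edges} and $O(\sqrt g)$ for graphs of genus $g\ge 1$
\cite{m-genus}.

Less is known if crossings are admitted. A graph is \emph{$k$-planar} if it has a
drawing in the plane in which each edge is crossed at most $k$ times \cite{pt}.
Bekos et al.~\cite{bbkr} have embedded the 1-planar graphs in 39 pages, and
Brandenburg \cite{b-ten} has reduced this number to ten. There are similar results
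for framed graphs and $k$-map graphs, which cover the optimal 2-planar graphs
\cite{bdggmr,b-map}. These approaches order the vertices along a skeleton of
uncrossed edges with small faces, which a general $k$-planar drawing does not have.
Queue layouts are of no direct help, since the queue number does not bound the book
thickness \cite{dehmw}. To our knowledge, the best published bound for $n$-vertex
$k$-planar graphs with $k\ge 2$ and large $n$ is $O(k\log n)$, due to Dujmovi\'c and
Frati \cite{df}. Its factor $k$ is the width of a layered separator, since each vertex
of a separator in a layer is given pages of its own. The lower bound from complete
graphs is only $\Omega(\sqrt k)$.

\medskip\noindent\textbf{Our contribution.}
We show that the book thickness of $k$-planar graphs is sublinear in $k$. It is
\[
O\big(k^{2/3}\log^8k\big)\ \text{ in general, and }\
O\big(k^{1/2}\Delta^{1/4}\log^8k\big)\ \text{ for maximum degree }\Delta .
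\]
Thus the right exponent is $1/2$ for graphs of degree $k^{o(1)}$. For unrestricted
degree we do not determine the exponent, but confine it to the range from $1/2$
to $2/3$.

There are three steps. First, we order the vertices of any planar graph such that
disjoint paths of length $r$ can form a twist of size only $O(r)$. On the
planarization of a $k$-planar drawing this is still linear in $k$. Therefore we
next reroute the edges in another planar graph, along paths of length $O(\log k)$,
such that $O(k)$ edges pass through each node. A twist then uses only a
polylogarithmic number of these bundles of edges. Finally, we gather the vertices
in bags and shuffle each bag, which shortens the twists in every bundle.

We use several known techniques. The splitting of a disk by three shortest paths
with Sperner's lemma is from Pilipczuk and Siebertz \cite{ps} and Dujmovi\'c et
al.~\cite{djmmuw}, and balanced splitting along a breadth-first search tree goes back to
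Lipton and Tarjan \cite{lt}. The repeated halving of the vertices that have an edge
across an earlier cut follows Bhatt et al.~\cite{bclr}. Representations of $k$-planar
graphs by paths in a planar graph are studied in \cite{dmw,hw}, where the paths
have length $\Theta(k)$. Our bags are derived from a weak coloring order, like the
neighborhood covers in \cite{gks}, and the estimate for a twist in a random
ordering is that of Malitz \cite{m-edges}.

\medskip
Section~\ref{sec:prelim} provides the tools. Planar graphs are ordered in
Section~\ref{sec:order}, and edges are rerouted in Section~\ref{sec:route}. The book
embedding is constructed in Section~\ref{sec:main}, and open problems are listed
in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We assume $k\ge2$, logarithms have base two, and all
constants in the $O$-notation are absolute. A \emph{geodesic} is a shortest path
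between its ends. Paths \emph{form a twist} if their pairs of ends do.

We use the following results. The first is the bound of Davies on the chromatic
number of circle graphs. The second is the bound of van den Heuvel et al.\ on the
weak coloring numbers of planar graphs.

\begin{proposition}[\cite{d}]\label{prop:davies}
If a vertex ordering has no twist of size greater than $s$, where $s\ge 2$, then the
edges can be embedded in $O(s\log s)$ pages using this ordering.
\end{proposition}

\begin{proposition}[\cite{hoqrs}]\label{prop:wcol}
For every $\ell\ge1$, the vertices of a planar graph can be ordered such that, for
each vertex $x$, there are $O(\ell^3)$ vertices $y$ that are the least vertex of some
path of length at most $\ell$ from $x$ to $y$.
\end{proposition}

We also use the Lov\'asz local lemma \cite{as}. It states that finitely many events
can be avoided simultaneously if each has probability at most $p$, each is mutually
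independent of all but at most $d$ others, and $\mathrm{e}p(d+1)\le1$.

Let $H$ be a triangulation of the sphere. Its faces are called \emph{triangles}. A
\emph{corner} is a pair $(v,\tau)$ of a vertex and an incident triangle. If we walk
around a tree $T\subseteq H$ keeping $T$ on the left, then we pass each corner at a
vertex of $T$ once. This cyclic sequence is the \emph{tour} of $T$. For any edge $e$
of $T$, the corners at the two components of $T-e$ form complementary intervals of
the tour.

\begin{lemma}\label{lem:tour}
Let $I$ be an interval of the tour of $T$. The vertices that have a corner in $I$ and
a corner not in $I$ lie on a single path of $T$.
\end{lemma}
\begin{proof}
Take the path between the vertices of the first and the last corner of $I$. Any
other vertex $w$ of $T$ is separated from this path by an edge $e$. The corners at the
component of $w$ in $T-e$ form an interval that avoids both ends of $I$. So it is
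contained in $I$ or disjoint from $I$. \qed
\end{proof}

Let $S$ be a connected subgraph of $H$. Each face of $S$ is an open disk that is
made of triangles. The \emph{height} of a vertex is its distance from $S$. We fix a
breadth-first search forest whose roots are the vertices of $S$. The \emph{leg} of a
vertex is its path to $S$ in this forest, and the legs of a triangle are those of its
vertices. Legs are geodesics. Two legs may run side by side for a long time, and
the next lemma replaces them by paths that keep their distance.

\begin{lemma}\label{lem:backbone}
Let $\rho\ge1$ be an integer, let $\tau$ be a triangle whose vertices have height greater than
$3\rho$, and let $p_1,p_2,p_3$ be the vertices of height $3\rho+1$ on its legs.
There is a tree containing $p_1,p_2,p_3$, all of whose vertices have height greater
than $2\rho$, and whose vertices are partitioned into the following subpaths:
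\begin{enumerate}[(i)]
\item at most three geodesics, called \emph{tracks}, at height greater than $3\rho$ and at
pairwise distance greater than $\rho$ in $H$, and
\item at most two paths with at most $\rho$ vertices each, called \emph{links}.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the part of the first leg from $p_1$ to $\tau$, which is a track. For
$j=2,3$, ascend the $j$-th leg from $p_j$ to the first vertex $q$ within distance
$\rho$ of the current tree. It exists, since the tops of the legs are adjacent. The
vertices before $q$, if any, form a track. Add them together with a shortest path
from $q$ to the tree. The new vertices of this path, if any, form a link. They are
within distance $\rho$ of the former tree, so they are not on the new track, and
within distance $\rho$ of $q$, so their height exceeds $2\rho$. \qed
\end{proof}

We call this tree the \emph{$\rho$-backbone} of $\tau$. The parts of the legs from
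$p_1,p_2,p_3$ down to $S$ are its \emph{stems}.

\section{Ordering Planar Graphs}\label{sec:order}

In this section, $H$ is a triangulation with at least four vertices and $r\ge1$ is an
integer. We first order the corners of $H$. Then each vertex takes the place of
one of its corners.

\subsection{Regions}

We grow a connected subgraph $S$ of $H$, whose vertices are partitioned into trees.
If $H$ is cut along $S$, then a face $f$ of $S$ becomes a triangulated polygon. Its
boundary vertices are copies of vertices of $S$, and each corner of $f$ at a vertex
of $S$ belongs to one copy. We traverse the boundary \emph{clockwise}, that is, with
$f$ on the right. This also orders the corners at the boundary cyclically.

A \emph{region} is such a polygon whose boundary vertices are divided, in clockwise
order, into three paths, called its \emph{sides}. These are the \emph{door} $D$, which may
be empty, and two non-empty \emph{walls} $L$ and $R$. We require that the corners of
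each side form an interval of the tour of one of the trees.

Initially, $S$ is the boundary of a triangle, and each of its vertices is a tree.
The other face of $S$ is the first region, with one vertex per side. A region $f$ is
split into \emph{children} by one of the following rules, which also define the
ordering $\sigma(f)$ of its corners. We write $f_{xy}$ for the child that
contains the clockwise boundary path of $f$ from $x$ to $y$. It is omitted if it
degenerates to an edge.

\medskip\noindent
(1) Suppose that the door is empty. Let $x$ be the first vertex of $L$ and $y$ the last
vertex of $R$. Let $\tau$ be the triangle of $f$ at the boundary edge $\edge{y}{x}$,
with third vertex $z$. Add the edges of $\tau$ to $S$. If $z$ is inside $f$, then
$\{z\}$ is a new tree and
\[
\sigma(f)=(x,\tau),\ \sigma(f_{xy}),\ (z,\tau),\ (y,\tau).
\]
Otherwise, let
$\sigma(f)=(x,\tau),\ \sigma(f_{xz}),\ (z,\tau),\ \sigma(f_{zy}),\ (y,\tau)$.

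\medskip
If the door is not empty, then color each vertex of the polygon by the side at
which its leg ends. By Sperner's lemma, some triangle $\tau$ has all three colors.
Let its legs end at $w\in D$, $x\in L$ and $y\in R$.

\medskip\noindent
(2) If $w,x,y$ are the vertices of $\tau$, then add the edges of $\tau$ to $S$ and let
\[
\sigma(f)=\sigma(f_{wx}),\ (x,\tau),\ \sigma(f_{xy}),\ (y,\tau),\ \sigma(f_{yw}),\ (w,\tau).
\]

\noindent
(3) Otherwise, we define a connected set $Y$ of vertices inside $f$ that is adjacent
to $w$, $x$ and $y$ in the polygon. If $\tau$ has a vertex of height at most $6r$,
then $Y$ consists of the vertices of its legs inside $f$, and there are no tracks. If
not, then $Y$ consists of the $2r$-backbone of $\tau$, the vertices of the stems inside
$f$, and the \emph{collar} of each track, which is the set of vertices within
distance $r$ of the track. The collars are disjoint and inside $f$ by
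Lemma~\ref{lem:backbone}. Span each collar by its track and a breadth-first search
forest rooted at the track. In either case, complete these edges to a spanning tree
$T$ of $H[Y]$. Add the new tree $T$ to $S$, together with one edge from $T$ to each of
$w,x,y$, and let
\[
\sigma(f)=\sigma(f_{wx}),\ \sigma(f_{xy}),\ \sigma(f_{yw}).
\]

In all cases, a child shares a path of at least two vertices with the boundary of $f$,
and this path meets at most two sides of $f$. We divide it into two walls, each within
one side of $f$. The remaining boundary vertices of the child belong to the new tree
and form its door. Hence each child is a region. It has fewer triangles than $f$, so
the recursion ends.

Note that every path in one of the trees has $O(r)$ vertices outside the at most three
tracks of this tree. Indeed, the tree has $O(r)$ vertices outside the collars, and the path
meets each collar in a subpath with at most $2r$ vertices off the track.

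\subsection{Vertex Ordering}

Let $\sigma$ be the ordering of the first region. The corners of any region form an
interval of $\sigma$, which consists of the intervals of at most three children and at
most three single corners.

\begin{lemma}\label{lem:runs}
The tour of a tree from rule (3) splits into at most six intervals, called \emph{runs},
such that each run is increasing in $\sigma$ and, of any two runs, one entirely
precedes the other in $\sigma$.
\end{lemma}
\begin{proof}
We claim that the corners of the walls of a region $f$ appear in $\sigma(f)$ in
clockwise order, from the beginning of $L$ to the end of $R$. Assume this for the
children. For rule (1) the claim follows, since $(x,\tau)$ is the first of these corners,
$(y,\tau)$ is the last, and $(z,\tau)$ lies between those of the two children if $z$
is on the boundary. For rules (2) and (3) we obtain that all corners at the boundary
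of $f$ appear in clockwise order, starting at a point of the door. This proves the
claim. It also shows that the corners of a non-empty door form at most two runs, one
before and one after the corners of the walls.

The tour of a tree from rule (3) consists of the corners of the doors of three
children, and these children occupy disjoint intervals of $\sigma$. \qed
\end{proof}

\begin{theorem}\label{thm:order}
For every $r\ge1$, every planar graph has a vertex ordering such that any twist of
pairwise vertex-disjoint paths of length at most $r$ has size $O(r)$.
\end{theorem}
\begin{proof}
Extend the graph to a triangulation $H$. Represent each vertex by any of its corners in
the first region, and order the vertices by $\sigma$. Consider a twist of $s\ge3$ disjoint
paths of length at most $r$.

First, we show that $O(r)$ of the paths meet a given track $Q$. Let $T$ be the tree
containing $Q$. Suppose that a path contains a vertex $q$ of $Q$. Then both of its
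ends are in the collar, and their roots on $Q$ are within distance $2r$ of $q$. As
$Q$ is a geodesic, this also holds for the distance along $Q$. Hence, if two paths
meet $Q$ in vertices more than $4r$ apart, then an edge of $Q$ separates the ends of
one from the ends of the other in $T$. So their ends do not alternate in the tour
of $T$. Now classify the paths meeting $Q$ by the set of runs that contain their
ends. There are at most 21 classes. On the union of one or two runs, $\sigma$ and the
tour induce the same cyclic order by Lemma~\ref{lem:runs}. Therefore the ends of any
two paths of a class alternate in the tour. As the paths are disjoint, a class has at
most $4r+1$ members.

Next, take a minimal region that contains more than $s$ of the $2s$ corners
representing the ends. One of its children $f$ contains at least $(s-2)/3$ and at most
$s$ of them. An interval with both ends of a member of the twist contains at least $s+1$
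ends. Hence at least $(s-2)/3$ paths have exactly one end represented in $f$.
Adjacent vertices share a triangle, so each of these paths has a vertex with a corner
in $f$ and a corner not in $f$. By Lemma~\ref{lem:tour}, applied to the sides of $f$,
all such vertices lie on three paths in the trees. They are thus covered by nine tracks
and $O(r)$ further vertices. It follows that $s=O(r)$. \qed
\end{proof}

\section{Rerouting $k$-Planar Drawings}\label{sec:route}

Let $G$ be given with a $k$-planar drawing. As usual, edges are simple polygonal arcs,
and no three of them cross in one point. Draw $k$ small concentric circles around each
vertex. Put a new vertex at each crossing and on each circle, subdivide each edge twice,
and add edges to obtain a triangulation $H$. The vertices of $G$ are called
\emph{real}. Each edge of $G$ has become a path in $H$, its \emph{route}, of length at
most $r=9k+3$. No inner vertex of a route is real, and a vertex that is not real lies
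on at most two routes. Due to the circles, real vertices are at distance greater
than $2k$ from each other. Hence a connected set of $O(k)$ vertices contains $O(1)$ real
vertices.

\subsection{Roads}

Again we grow a connected subgraph $S$ of $H$. Now its vertices are partitioned into
connected subgraphs of $S$, called \emph{roads}. A road is a \emph{track}, which is a
geodesic of $H$, or a \emph{hub}, which has $O(r)$ vertices. An edge of $S$ between
different roads is a \emph{joint}. Initially, $S$ is the boundary of a triangle and is
a single hub.

If a route with an end $u$ meets $S$, then its first vertex in $S$, as seen from $u$, is
the \emph{contact} of $u$ on this route. The contact moves towards $u$ as $S$ grows,
and we want it to move only $O(\log k)$ times. This is enforced by weights on the
triangles. Let $\lambda=2400r$. Each joint contributes $\lambda$ to each of its two
triangles. Moreover, some real vertices outside $S$ are \emph{active}. An active vertex
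has a weight, which it contributes to one fixed incident triangle. Initially, no vertex
is active. The weight of a face of $S$ is the total weight of its triangles.

As long as some face $f$ of $S$ contains a vertex, we perform the following \emph{step}
on $f$. Heights and legs refer to $S$ at the beginning of the step.

\begin{enumerate}[(a)]
\item Choose a triangle $\tau$ in $f$ as follows. If $S_\tau$ is obtained from $S$ by
adding the edges and legs of $\tau$, then each face of $S_\tau$ in $f$, except for $\tau$,
has at most half of the weight of $f$.
\item If $\tau$ has a vertex of height at most $3r$, then replace $S$ by $S_\tau$.
Otherwise, add the $r$-backbone of $\tau$ and its stems to $S$. The tracks of the
backbone become roads. The components induced in $S$ by the other new vertices are
the \emph{new hubs}.
\item Suppose that a new hub $A$ and another road have no joint between them, but are
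connected by a subpath of a route that has no edge and no inner vertex in $S$. Then
add this subpath to $S$ and its inner vertices to $A$. Repeat this as long as possible.
\item Vertices that have entered $S$ are no longer active. Consider any other real vertex
$u$ in $f$. If $u$ is active, then multiply its weight by $3/2$. Otherwise, $u$ becomes
active with weight $1$ if one of its contacts existed before the step and has moved.
\end{enumerate}

The triangle in (a) exists. Namely, the triangles of $f$ form a tree if we join them
across the edges that are neither in $S$ nor in the breadth-first search forest. Let
$\tau$ be a weighted centroid of this tree. If the whole forest and the edges of $\tau$ are
added to $S$, then the faces in $f$ are $\tau$ and the branches at $\tau$. The forest edges
that are not on the legs of $\tau$ form pendant trees, whose removal merges no faces.
Each step adds an edge, since $f\neq\tau$. So finally $S$ contains all vertices of $H$.

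\begin{lemma}\label{lem:weight}
After each step, every face of $S$ that contains a vertex has weight at most $100\lambda$,
and every hub has at most $600r$ vertices. Each contact moves $O(\log k)$ times.
\end{lemma}
\begin{proof}
Consider a step on a face $f$ of weight at most $100\lambda$. Its boundary walk passes
joints at most 100 times, so it visits at most 100 roads. Part (b) creates at most three
tracks and five hubs, and these hubs have at most $12r$ vertices. It creates at most ten joints.
For a backbone, these are among four edges between its tracks and links and the two end
edges of each stem. Part (c) adds at most $5\cdot108$ subpaths. Hence the new hubs have
at most $600r$ vertices in total. A contact that moves goes to a vertex of height at
most $r$, and thus to a new hub. It is then an inner vertex of its route, unless its own
end has entered $S$. So at most $4\cdot600r=\lambda$ vertices become active.

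We claim that after (b), a face in $f$ that contains a vertex has at most $50\lambda$ of the
old weight. This is clear if $S$ is replaced by $S_\tau$. So suppose that a backbone is
added. Call a triangle \emph{low} if it has a vertex of height at most $r$. All triangles of
positive old weight are low, since an active vertex has a contact, and $\tau$ is not low.
It suffices to show that two low triangles in different faces of $S_\tau$ are also in
different faces after (b).

Let $C$ be a cycle of $S_\tau$ that separates them, and let $C^+$ be the set of edges of $C$
that are neither in the old graph $S$ nor on a stem. Either all degrees in $C^+$ are even,
or exactly two are odd, and these are at upper ends of stems. Let $Z$ be $C^+$ in the first
case. In the second, let $Z$ be the symmetric difference of $C^+$ and the path of the backbone
between these two vertices. Then all degrees in $Z$ are even, and all its vertices have height
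greater than $2r$. An edge set with even degrees defines a 2-coloring of the triangles that
changes exactly across its edges. The vertices of height at most $r$ induce a connected
subgraph that is disjoint from $Z$. So our two triangles have the same color for $Z$, and
different colors for $C$. Hence they have different colors for the symmetric difference of $C$
and $Z$. This edge set is contained in $S$ after (b), which proves the claim.

A subpath added in (c) splits a face in two. Its ends are in different roads, so both parts
of the former boundary walk pass a joint. Thus each of the two faces loses at least one passage
of a joint and gains exactly one, and its weight from joints is at most that of the former face.
Altogether, a face in $f$ that contains a vertex after the step has weight at most
\[
\tfrac32\cdot50\lambda+20\lambda+\lambda<100\lambda .
\]

Finally, when a contact of $u$ moves for the first time, $u$ enters $S$ or is active afterwards.
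Each further move multiplies the weight of $u$ by $3/2$, unless $u$ enters $S$. This weight
never exceeds $100\lambda=O(k)$. \qed
\end{proof}

\subsection{Short Paths}

We now contract the hubs and short pieces of the tracks. The vertices of the resulting graph
are called \emph{nodes}.

\begin{theorem}\label{thm:route}
For every $k$-planar graph $G$ there are a planar graph $N$, a non-empty connected set $X_v$ of
$O(1)$ nodes for each vertex $v$, and a path $P_e$ of length $O(\log k)$ from $X_u$ to $X_v$ for each
edge $e=\edge{u}{v}$, such that every node is in $O(1)$ of the sets $X_v$ and is an inner node of
$O(k)$ of the paths $P_e$.
\end{theorem}
\begin{proof}
Cut each track into consecutive \emph{pieces} of $r$ vertices, where the last one may be shorter.
Obtain $N$ from the final graph $S$ by contracting each hub and each piece. The \emph{vicinity} of a
hub is the hub itself. The vicinity of a piece is the part of its track within distance $c_1r$ of the
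piece, where $c_1$ is a sufficiently large constant. Vicinities are connected sets of $O(k)$ vertices.
Let $X_v$ be the set of nodes whose vicinity contains $v$. It consists of one hub or of $O(1)$
consecutive pieces, and every node is in $O(1)$ of these sets. A node is \emph{near} a route if
its vicinity meets the route.

Consider a step on a face $f$ and a subpath $\Gamma'$ of a route $\Gamma$. Suppose that $\Gamma'$ is inside
$f$, except possibly for its last vertex, and that both of its ends are in $S$ after the step. We
claim that the nodes containing these ends are connected in $N$ by a path of $O(1)$ nodes near $\Gamma$.

After the step, $\Gamma'$ visits at most one road that is not a new hub. For if its last vertex is on
the boundary of $f$, then its height is at most $r$ and it misses the new tracks. Otherwise it visits
only new roads, and the new tracks are more than $r$ apart. By (c), there is a joint between any two
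distinct roads that $\Gamma'$ visits consecutively. So the ends of $\Gamma'$ are connected through a sequence
of at most six distinct roads, each of which meets $\Gamma$. Suppose that one of them is a track, and let
$q$ be a vertex of $\Gamma$ on it. We enter and leave this track at vertices that are on $\Gamma$ or are adjacent to a hub
meeting $\Gamma$. They are within distance $O(r)$ of $q$ in $H$, and hence along the track, which is a
geodesic. So we use $O(1)$ pieces, and they are near $\Gamma$ by the choice of $c_1$. This proves the claim.

Now let $\Gamma$ be the route of $e=\edge{u}{v}$. When $\Gamma$ meets $S$ for the first time, the contacts of $u$
and $v$ are in the initial hub, or the claim applies to the subpath between them. Whenever one of them
moves, the claim applies to the subpath from its new to its old position. In the end, the contacts are
$u$ and $v$. By Lemma~\ref{lem:weight}, there is a connected set of $O(\log k)$ nodes near $\Gamma$ that meets
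$X_u$ and $X_v$. Let $P_e$ be a shortest path from $X_u$ to $X_v$ in this set. An inner node of $P_e$ is
not in $X_u\cup X_v$, so its vicinity contains an inner vertex of $\Gamma$. For a given node, this holds for
$O(k)$ routes. \qed
\end{proof}

\section{Embedding $k$-Planar Graphs}\label{sec:main}

Let $G$ be a $k$-planar graph of maximum degree $\Delta\ge1$, and take $N$, $X_v$ and $P_e$ from
Theorem~\ref{thm:route}. The \emph{bundle} $E_x$ of a node $x$ is the set of edges $e$ of $G$ such that $x$ is
an inner node of $P_e$. It has $O(k)$ edges. We fix an integer $m$ with $k^{2/3}\le m\le k$, which is
specified later.

\subsection{Bags}

An \emph{ordering by bags} is a vertex ordering that lists the classes of a given ordered partition, called
\emph{bags}, one after another. The ordering within each bag is free.

\begin{lemma}\label{lem:bags}
The vertices of $G$ have an ordered partition into bags of size $O(m)$ such that
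\begin{enumerate}[(i)]
\item the ends of the edges of any bundle lie in $O((k/m)\log^3k)$ bags, and
\item in any ordering by bags, each twist is covered by $O(\log^4k)$ bundles and the edges incident to
$O(\log^7k)$ bags.
\end{enumerate}
\end{lemma}
\begin{proof}
For a vertex $v$, let $U_v$ consist of $X_v$ and the inner nodes of the paths $P_e$ of the edges at $v$.
The graph $N[U_v]$ is connected and has diameter at most $\ell=O(\log k)$. For a node $x$, let
$W_x=\{v: x\in U_v\}$. This set has size $O(k)$ and contains the ends of the edges of $E_x$. Order the nodes
by Proposition~\ref{prop:wcol}, and call the least node of $U_v$ the \emph{owner} of $v$. If $v\in W_x$, then
its owner is the least node of a path of length at most $\ell$ from $x$ to the owner. So the vertices of $W_x$ have
$O(\log^3k)$ owners. A node $y$ owns $O(k)$ vertices, since they are in $W_y$.

Choose $x_v\in X_v$ and a path $M_v$ of length at most $\ell$ in $N[U_v]$ from $x_v$ to the owner of $v$.
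Mark the edges of all these paths. A node $x$ is on $M_v$ only if $v\in W_x$, so it has $O(k)$ marked edges.
Divide the edges around $x$ in a planar drawing of $N$ into $O(k)$ intervals with at most one marked edge each.
Then replace $x$ by a rooted binary tree of depth $O(\log k)$, its \emph{expansion}, with one leaf for each interval.
Doing so for all nodes gives a planar graph $N'$, in which the expansions and the marked edges form a
subgraph of maximum degree at most three. Place each vertex $v$ at the root of the expansion of $x_v$. Each node
of $N'$ carries $O(1)$ vertices.

Consider an owner $y$ and only the vertices $v$ owned by $y$. The edges of their paths $M_v$ and the
expansions of the nodes on these paths form a connected graph of radius $O(\log^2k)$. Take a breadth-first
search tree of it. Repeatedly cut off a minimal rooted subtree that carries at least $m$ of these vertices,
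and take the remainder as a last subtree. Each subtree carries at most $3m+O(1)$ vertices, which form a bag
if there are any. So $y$ has $O(k/m)$ bags, and (i) follows. The subtrees of one owner are disjoint. They
meet the expansion of $x$ only if this owner owns a vertex of $W_x$. Hence a node of $N'$ lies in the
subtrees of $O(\log^3k)$ bags. The root of the subtree of a bag is its \emph{center}.

For an edge $e=\edge{u}{v}$, walk in $N'$ from the center of the bag of $u$ through its subtree to the place
of $u$. Continue through the expansions of $X_u$, $P_e$ and $X_v$ to the place of $v$, and from there through
the subtree of the bag of $v$ to its center. This walk contains a path $P'_e$ between the two centers, of length at most
$\ell'=O(\log^2k)$. If $P'_e$ contains a node $z$ in the expansion of $x$, then $e\in E_x$, or $x\in X_u\cup X_v$,
or $z$ is in one of the two subtrees. Thus the edges $e$ with $z\in P'_e$ are covered by one bundle and the edges
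incident to $O(\log^3k)$ bags.

Apply Theorem~\ref{thm:order} to $N'$ and $\ell'$. Order the bags by their centers, breaking ties arbitrarily.
Given a twist in an ordering by bags, choose a maximal subset of its edges whose paths $P'_e$ are pairwise
disjoint. Let $a_1<\cdots<a_t<b_1<\cdots<b_t$ be their ends. If $t\ge2$, then consecutive terms of this sequence
belong to different edges, so their bags have different centers. Hence the $t$ paths form a twist, and
$t=O(\ell')$. They have $O(\log^4k)$ nodes in total, and by maximality the path of each edge of the given twist
contains one of these nodes. This proves (ii). \qed
\end{proof}

A bag with vertices of high degree may meet arbitrarily many bundles. By planarity, however, only a few of
them have many ends in the bag. Each set $X_v$ intersects $O(1)$ others. So there is a constant $c_2$ such
that among any $c_2$ vertices there are three whose sets $X_v$ are pairwise disjoint. A bag is \emph{rich}
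for a node $x$ if at least $c_2$ of its vertices are ends of edges of $E_x$.

\begin{lemma}\label{lem:rich}
Each bag is rich for $k^{O(1)}$ nodes.
\end{lemma}
\begin{proof}
A bag contains $O(k^3)$ triples. So it suffices to fix $u,v,w$ with pairwise disjoint sets $X_u,X_v,X_w$ and to
count the nodes $x$ such that $E_x$ has an edge at each of $u,v,w$. For any such $x$, choose an edge of $E_x$ at each
of the three vertices, and let $I_x$ be the set of inner nodes of their paths. This set is connected, has
$O(\log k)$ nodes, and has a neighbor in each of $X_u,X_v,X_w$.

If $z\in I_x$, then $z$ and $x$ are inner nodes of a common path $P_e$. Hence a node $z$ is in $I_x$ for
$O(k\log k)$ nodes $x$. So all but $O(k\log k)$ of the sets $I_x$ avoid $X_u\cup X_v\cup X_w$, and each of them
meets $O(k\log^2k)$ others. Three disjoint sets $I_x$ avoiding $X_u\cup X_v\cup X_w$ would give a $K_{3,3}$-minor
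in $N$. Therefore there are $O(k\log^2k)$ nodes $x$. \qed
\end{proof}

\subsection{Shuffling the Bags}

\begin{lemma}\label{lem:shuffle}
There is an ordering by bags such that
\begin{enumerate}[(i)]
\item any twist within a bundle has size $O((k/\sqrt m)\log^2k)$, and
\item if $\Delta\le k$, then any twist of edges incident to one bag has size $O(\sqrt{m\Delta})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the vertices of each bag independently and uniformly at random. Let $E'_x$ be the set of edges of $E_x$ both
of whose ends are in bags that are rich for $x$. We consider the following pairs $(F,B)$ of an edge set and a bag:
all pairs $(E'_x,B)$ such that $B$ is rich for $x$ and, if $\Delta\le k$, all pairs in which $F$ is the set of edges
incident to $B$. Let $n(F,B)$ be the number of edges of $F$ with an end in $B$, and let
\[
s(F,B)=\big\lceil 6\sqrt{n(F,B)}+c_3\log k\big\rceil
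\]
for a constant $c_3$. The pair is \emph{bad} if there are $s(F,B)$ disjoint edges in $F$, each with a chosen end in $B$,
such that the chosen ends and the other ends put these edges in the same order.

Write $n=n(F,B)$ and $s=s(F,B)$. There are at most $\binom{2n}{s}$ choices for the edges and their ends. If the
positions of all other vertices are fixed, then all $s!$ orders of the chosen ends are equally likely. So the pair
is bad with probability at most
\[
\binom{2n}{s}\frac1{s!}\le\Big(\frac{2\mathrm{e}^2n}{s^2}\Big)^s\le2^{-s}\le k^{-c_3}.
\]
This event is determined by the orderings of the $k^{O(1)}$ bags that contain an end of an edge of $F$. Conversely, a given
bag contains such an end for only $k^{O(1)}$ pairs. For the pairs $(E'_x,B)$ this follows from Lemma~\ref{lem:rich},
since each node has $O(k)$ rich bags. For the others it follows from $\Delta\le k$. If $c_3$ is large enough, then the
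local lemma yields an ordering without bad pairs. In this ordering, a twist within $F$ has fewer than $s(F,B)$ left ends
in $B$, and likewise for right ends. As $m\ge k^{2/3}$, this proves (ii).

For (i), let the ends of $E_x$ lie in $\beta=O((k/m)\log^3k)$ bags. The edges of a twist are disjoint, so at most $c_2\beta$
of them are in $E_x\setminus E'_x$. Count the others by the bag of their left end. Since
$\sum_B n(E'_x,B)\le2|E_x|=O(k)$, the Cauchy--Schwarz inequality bounds the size of the twist by
\[
c_2\beta+\sum_{B\text{ rich for }x}s(E'_x,B)=O\big(\sqrt{\beta k}+\beta\log k\big)
=O\Big(\frac{k\log^{3/2}k}{\sqrt m}+\frac{k\log^4k}{m}\Big).
\]
This is $O((k/\sqrt m)\log^2k)$, since $m\ge k^{2/3}$. \qed
\end{proof}

\begin{theorem}\label{thm:main}
Every $k$-planar graph has a book embedding in $O(k^{2/3}\log^8k)$ pages. If its maximum degree is $\Delta$, then
$O(k^{1/2}\Delta^{1/4}\log^8k)$ pages suffice.
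\end{theorem}
\begin{proof}
Use the ordering from Lemma~\ref{lem:shuffle}. Any subset of a twist is a twist, and a twist has $O(m)$ edges incident
to one bag. By Lemma~\ref{lem:bags}(ii), every twist has size
\[
O\big((k/\sqrt m+m)\log^7k\big),
\]
which is $O(k^{2/3}\log^7k)$ for $m=\lceil k^{2/3}\rceil$. Proposition~\ref{prop:davies} gives the first bound.

The first bound implies the second if $\Delta\ge k^{2/3}$. Otherwise, let $m=\lceil k/\sqrt\Delta\rceil$, so that
$k^{2/3}\le m\le k$. Now Lemma~\ref{lem:shuffle}(ii) applies, and every twist has size
\[
O\big((k/\sqrt m+\sqrt{m\Delta})\log^7k\big)=O(k^{1/2}\Delta^{1/4}\log^7k).
\]
Again we conclude by Proposition~\ref{prop:davies}. \qed
\end{proof}

The exponent $1/2$ cannot be lowered, even for graphs of small degree.

\begin{lemma}\label{lem:lower}
For large $k$, there are $k$-planar graphs of maximum degree at most $2\log k$ with book thickness $\Omega(\sqrt k)$.
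\end{lemma}
\begin{proof}
Malitz \cite{m-edges} has shown that there are $d$-regular graphs with $n$ vertices that need
$\Omega(\sqrt d\,n^{1/2-1/d})$ pages. Choose an even $d$ between $\log k$ and $2\log k$, and let $n=\lfloor2k/d\rfloor$.
Then $n^{1/d}\le2$, so the bound is $\Omega(\sqrt k)$. The graph has at most $k$ edges, so a straight-line drawing in general
position is $k$-planar. \qed
\end{proof}

\begin{corollary}
If $2\log k\le\Delta\le k^{o(1)}$, then the largest book thickness of $k$-planar graphs of maximum degree at most $\Delta$ is
$k^{1/2+o(1)}$. It is within a polylogarithmic factor of $\sqrt k$ if, in addition, $\Delta\le\log^{O(1)}k$.
\end{corollary}

\section{Conclusion}\label{sec:conclusion}

We have shown that $k$-planar graphs can be embedded in $O(k^{2/3}\log^8k)$ pages, and that the right exponent is $1/2$ for
graphs of degree $k^{o(1)}$. For unrestricted degree a gap remains between the exponents $1/2$ and $2/3$. It comes from the bags,
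which must be large to shorten the twists in a bundle and small to limit the twists at their own vertices. We conjecture
that $k^{1/2+o(1)}$ pages always suffice.

Our constants are large, and we do not improve the bound of ten pages for 1-planar graphs \cite{b-ten}. It would be
interesting to find a small bound for 2-planar graphs. We also ask whether the sublinear dependence on $k$ can be combined
with the factor $\sqrt g$ of Malitz \cite{m-genus} for drawings on a surface of genus $g$.

\end{document}
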